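\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\renewcommand{\L}{\Lambda}
\newcommand{\bord}{\partial_\infty}
\newcommand{\scr}{\mathscr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}

\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}

\title[Regularity at one point and rigidity]{On regularity at one point and rigidity for limit sets of convex representations}
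\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given two Zariski-dense convex (that is, projective Anosov) representations of hyperbolic groups in $\PGL(d,\R)$, $d\geq3$, we prove that if a germ of diffeomorphism matches their limit sets up to an explicit finite order at a single point, then the limit sets are projectively equivalent and the groups are commensurable. No isomorphism between the groups is assumed, and for $d=3$ the order cannot be lowered. We also prove that every sufficiently smooth local equivalence between such limit sets is locally projective. In particular, a divisible strictly convex set other than an ellipsoid is determined by the diffeomorphism type of the germ of its boundary at any one point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a non-elementary word hyperbolic group $\G$. Following Sambarino \cite{sambarino}, a representation $\rho:\G\to\PGL(d,\R)$ is called \emph{convex} when it admits continuous equivariant maps $\xi:\bord\G\to\P(\R^d)$ and $\xi^*:\bord\G\to\P((\R^d)^*)$ with $\xi(x)\oplus\ker\xi^*(y)=\R^d$ for all $x\neq y$. An irreducible representation is convex exactly when it is projective Anosov (Labourie \cite{labourie}, Guichard--Wienhard \cite{gw}). The compact set $\L_\rho=\xi(\bord\G)$ is the \emph{limit set} of $\rho$.

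This set is seldom smooth, and a number of rigidity theorems make this precise. The boundary of a divisible strictly convex set is of class $C^2$ only if the set is an ellipsoid (Benz\'ecri \cite{benzecri}, see also Benoist \cite{convexes1}). Sambarino \cite{sambarino} bounds the product of the H\"older exponent of $\xi$ and the entropy of $\rho$, and characterizes the Klein model by the case of equality. Potrie--Sambarino \cite{ps}, Zimmer \cite{zimmer} and Zhang--Zimmer \cite{zz} obtain further restrictions from the smoothness of $\L_\rho$. These results compare a limit set with a smooth model. They do not say whether two irregular limit sets can look alike.

The purpose of this work is to show that they cannot, even near a single point and up to an arbitrary change of coordinates. We denote by $d_\P$ the angular distance on $\P(\R^d)$. When $r>1$ is not an integer, $C^r$ stands for the usual H\"older class.

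\begin{defi}
Two pointed subsets $(\L_1,x_1)$ and $(\L_2,x_2)$ of $\P(\R^d)$ \emph{agree to order $r$} if there is a germ of $C^r$-diffeomorphism $f$ of $\P(\R^d)$ such that $f(x_1)=x_2$ and
\begin{align*}
d_\P(f(w),\L_2)&=O(d_\P(w,x_1)^r)\quad\textrm{for }w\in\L_1,\\
d_\P(f^{-1}(w),\L_1)&=O(d_\P(w,x_2)^r)\quad\textrm{for }w\in\L_2.
\end{align*}
\end{defi}

Let $\lambda_1(g)\geq\cdots\geq\lambda_d(g)$ be the logarithms of the moduli of the eigenvalues of a lift of $g\in\PGL(d,\R)$ with determinant $\pm1$, and put
$$\kappa_\rho=\sup\left\{\frac{\lambda_1(\rho\g)-\lambda_d(\rho\g)}{\lambda_1(\rho\g)-\lambda_2(\rho\g)}:\g\in\G\textrm{ non-torsion}\right\}.$$
This number is finite for a projective Anosov representation. Comparing $\g$ with $\g^{-1}$ shows that $\kappa_\rho\geq2$ when $d\geq3$. Our main result is the following.

\begin{teoA}
Let $\rho_i:\G_i\to\PGL(d,\R)$, $i=1,2$, be Zariski-dense convex representations with $d\geq3$. Assume that, for some points $x_i\in\L_{\rho_i}$, the pointed sets $(\L_{\rho_1},x_1)$ and $(\L_{\rho_2},x_2)$ agree to an order
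$$r>\max\{\kappa_{\rho_1},\kappa_{\rho_2}\}.$$
Then there exists $g\in\PGL(d,\R)$ such that $g\L_{\rho_1}=\L_{\rho_2}$ and $gx_1=x_2$. Moreover, $g\rho_1(\G_1)g^{-1}\cap\rho_2(\G_2)$ has finite index in both groups.
\end{teoA}

Observe that no relation between $\G_1$ and $\G_2$ is assumed, and that there is no hypothesis on the topology or on the dimension of the limit sets.

The closest results we know of belong to conformal dynamics. Tukia \cite{tukia} proves that an equivariant map between limit sets of M\"obius groups is rigid as soon as it has an invertible derivative at one radial limit point. Without equivariance, the smooth symmetries of dynamically defined Cantor sets of the line were studied by Cooper--Pignataro \cite{cp}, and the local isomorphisms between Julia sets by Dujardin--Favre--Gauthier \cite{dfg} and Ji--Xie \cite{jixie}. In a non-conformal setting, Algom--Hochman \cite{ah} treat similarities mapping a self-affine carpet into itself, and Benz\'ecri's compactness theorem \cite{benzecri} implies that a divisible convex set is determined by the \emph{projective} type of a germ of its boundary.

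As in these works, we magnify $f$ by elements of the two groups. Two difficulties appear. Since $\kappa_\rho\geq2$, the non-linear terms of $f$ survive, so the limits are polynomial maps. More seriously, the two groups contract towards $x_1$ and $x_2$ along ellipsoids of unrelated shapes, so the limits may fail to be invertible.

We show that one non-invertible limit produces a family of such maps whose images cover the limit set. Benoist's theorem on the limit cone forces uncountably many of them to be transverse to the hyperplanes $\ker\xi^*$ (Section \ref{s:poly}). On the other hand, transverse maps are isolated, because otherwise the limit set would contain a projective line (Section \ref{s:isolation}). The line is built by accumulating small displacements of comparable size, an idea that we borrow from Fraser--Henderson--Olson--Robinson \cite{fhor}.

\section{Examples}

\subsection{Benoist representations}
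Let $\Omega\subset\P(\R^d)$, $d\geq3$, be a strictly convex open set which is \emph{divisible}, meaning that a discrete subgroup of $\PGL(d,\R)$ acts cocompactly on it. By Benoist \cite{cones,convexes1} this group is hyperbolic, its inclusion $\rho$ is convex with limit set $\partial\Omega$, and it is Zariski-dense unless $\Omega$ is an ellipsoid. By Guichard \cite{guichard}, $\kappa_\rho$ is the optimal convexity exponent $\beta_\Omega$ of $\partial\Omega$. Theorem A thus reads as follows.

\begin{cor}
Let $\Omega_1$ and $\Omega_2$ be divisible strictly convex sets which are not ellipsoids. If $(\partial\Omega_1,x_1)$ and $(\partial\Omega_2,x_2)$ agree to an order $r>\max\{\beta_{\Omega_1},\beta_{\Omega_2}\}$, then a projective transformation sends $\Omega_1$ to $\Omega_2$ and $x_1$ to $x_2$.
\end{cor}

By contrast, any two of these boundaries are locally $C^1$-equivalent, being $C^1$ hypersurfaces.

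\begin{obs}\label{obs:sharp}
The bound in Theorem A is sharp for $d=3$. Near the attracting point of $\rho\g$, the curve $\partial\Omega$ is the graph of a function $\varphi$ over its tangent line. Invariance gives $\varphi(t)=O(|t|^\beta)$, where $\beta$ is the value of $(\lambda_1-\lambda_3)/(\lambda_1-\lambda_2)$ at $\rho\g$. Hence, if $r<\min\{\kappa_{\rho_1},\kappa_{\rho_2}\}$, any two such curves agree to order $r$ at suitable points. There are uncountably many projectively inequivalent divisible strictly convex sets in the plane (see Goldman \cite{goldman}), so there are inequivalent pairs whose exponents are arbitrarily close. Thus no positive constant can be subtracted from the bound.
\end{obs}

\subsection{Hitchin representations}
Labourie \cite{labourie} proves that a Hitchin representation of a closed surface group in $\PSL(d,\R)$ is convex and that its limit set is a curve of class $C^1$. The Zariski-dense ones are dense in the Hitchin component.

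\begin{cor}
Let $\rho_1$ and $\rho_2$ be Zariski-dense Hitchin representations in $\PSL(d,\R)$, $d\geq3$, of two closed surface groups. If a smooth diffeomorphism between open subsets of $\P(\R^d)$ sends an arc of $\L_{\rho_1}$ to an arc of $\L_{\rho_2}$, then the two surfaces have a common finite cover on which $\rho_1$ and $\rho_2$ are conjugate in $\PGL(d,\R)$.
\end{cor}

\subsection{Schottky groups}
Large powers of generic elements of $\PGL(d,\R)$ generate free groups whose inclusions are convex and Zariski-dense. Their limit sets are Cantor sets, which have many piecewise projective symmetries. Nevertheless, by Theorem A, the germ of such a Cantor set at one point determines the whole set.

\section{Rigidity statements}

When the limit sets correspond exactly, the diffeomorphism itself is rigid.

\begin{teoB}
Let $\rho_1$, $\rho_2$ and $r$ be as in Theorem A, and let $f:U\to V$ be a $C^r$-diffeomorphism between open subsets of $\P(\R^d)$ with $f(U\cap\L_{\rho_1})=V\cap\L_{\rho_2}$. Then every point of $U\cap\L_{\rho_1}$ has a neighborhood in $\L_{\rho_1}$ on which $f$ coincides with a projective transformation sending $\L_{\rho_1}$ onto $\L_{\rho_2}$.
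\end{teoB}

Schottky groups show that the projective transformation may depend on the point. Taking $\rho_1=\rho_2$ gives a description of all the local symmetries of a limit set.

\begin{cor}\label{cor:aut}
Let $\rho:\G\to\PGL(d,\R)$, $d\geq3$, be convex and Zariski-dense. Then $\rho(\G)$ has finite index in the stabilizer of $\L_\rho$ in $\PGL(d,\R)$. If $r>\kappa_\rho$, every germ of $C^r$-diffeomorphism preserving $\L_\rho$ coincides on $\L_\rho$ with an element of this stabilizer.
\end{cor}

For equivariant maps one obtains an analogue of Tukia's theorem.

\begin{teoC}
Let $\rho_1$, $\rho_2$ and $r$ be as in Theorem A, with $\G_1=\G_2$, and let $\phi:\L_{\rho_1}\to\L_{\rho_2}$ be the equivariant homeomorphism. Assume that, at some point $x\in\L_{\rho_1}$, there is a germ of $C^r$-diffeomorphism $f$ such that
$$d_\P(\phi(w),f(w))=O(d_\P(w,x)^r)\quad\textrm{for }w\in\L_{\rho_1}.$$
Then $\rho_1$ and $\rho_2$ are conjugate.
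\end{teoC}

These statements are proved in Section \ref{s:rigidity}. Zariski-density in $\PGL(d,\R)$ is used in an essential way in Section \ref{s:isolation}, and we do not treat smaller Zariski closures. We do not know the optimal value of $r$ in Theorems B and C.

\section{Convex representations}\label{s:convex}

From now on $d\geq3$. A Zariski-dense convex representation has finite kernel and discrete image, and we replace the group by its image. In this section $\G\subset\PGL(d,\R)$ is such a group, $\L$ is its limit set, identified with $\bord\G$, and $\kappa=\kappa_\rho$. For $x\in\L$ put $H_x=\P(\ker\xi^*(x))$, so that
\begin{equation}\label{eq:trans}
H_x\cap\L=\{x\}.
\end{equation}

We will use the following standard facts (see \cite{gw,sambarino}). The group $\G$ acts minimally on $\L$ and cocompactly on triples of distinct points. A non-torsion element $\g$ is proximal, with attracting point $\g_+$ and repelling hyperplane $H_{\g_-}$. The pairs $(\g_+,\g_-)$ are dense in the space $\L^{(2)}$ of pairs of distinct points. The letters $C$ and $c$ denote positive constants, and $\asymp$ denotes equality up to such constants.

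\begin{lema}\label{lema:zariski}
Let $U\subset\L$ be open and non-empty. For every $w\in\L$ the set $\{g\in\G:gw\in U\}$ is Zariski-dense in $\PGL(d,\R)$. Consequently, the image of $U$ under any equivariant map from $\L$ to a manifold of partial flags of $\R^d$ is Zariski-dense.
\end{lema}

\begin{proof}
By minimality, finitely many translates of $U$ cover $\L$. Hence finitely many left translates of the given set cover $\G$. The lemma follows because $\PGL(d,\R)$ is Zariski-irreducible and acts transitively on flags.
\end{proof}

\begin{lema}\label{lema:noline}
The set $\L$ contains no projective line.
\end{lema}

\begin{proof}
Such a line would meet every $H_x$, hence contain every $x\in\L$ by (\ref{eq:trans}). But $\L$ is Zariski-dense and $d\geq3$.
\end{proof}

Denote by $\Delta$ the group of those $g\in\PGL(d,\R)$ such that $g\L=\L$ and $gH_x=H_{gx}$ for all $x\in\L$. The next lemma is well known.

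\begin{lema}\label{lema:delta}
The group $\Delta$ is discrete and contains $\G$ with finite index. Every sequence of distinct elements of $\Delta$ has a subsequence converging to a constant $p\in\L$, locally uniformly off $H_q$ for some $q\in\L$.
\end{lema}

\begin{proof}
The group $\Delta$ is closed and its Lie algebra is normalized by $\G$, so this algebra is an ideal of $\mathfrak{sl}(d,\R)$. It vanishes since $\L\neq\P(\R^d)$.

Let $g_n\in\Delta$ be distinct. We may assume that lifts of norm one of $g_n$ and $g_n^{-1}$ converge to matrices $A$ and $B$, and then $AB=BA=0$. Choose $z\in\L$ with $\xi^*(z)\circ B\neq0$, and assume that $g_nz\to p$. Then $H_p$ is the kernel of $\xi^*(z)\circ B$, which contains $\im A$. For $x\in\L$ outside $\ker A$ we get $Ax\in\L\cap H_p=\{p\}$, hence $\im A=p$. In the same way there are $q,z'\in\L$ such that $H_q$ is the kernel of $\xi^*(z')\circ A$. As $A$ has rank one, $H_q=\P(\ker A)$. This proves the convergence. It follows that $\Delta$ acts properly on triples of distinct points of $\L$, and since $\G$ acts cocompactly, it has finite index.
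\end{proof}

\subsection{Affine charts}
For $y\in\L$ let $\A_y=\P(\R^d)-H_y$. This affine space contains $\L-\{y\}$ as a closed subset. For $(x,y)\in\L^{(2)}$ let $T_{x,y}$ be the space $\A_y$ with origin at $x$. Taking graphs identifies $T_{x,y}$ with $\Hom(x,\ker\xi^*(y))$, and we give it the operator norm $|\cdot|$. One has
$$T_{x,y}=L_{x,y}\oplus W_{x,y},$$
where $L_{x,y}$ is the projective line through $x$ and $y$ with $y$ removed, and $W_{x,y}=H_x\cap\A_y$.

An element $a\in\G$ induces a linear map $T_{a^{-1}x,a^{-1}y}\to T_{x,y}$. When the pair $(x,y)$ is understood, $\|a\|$ and $\|a^{-1}\|$ denote the norms of this linear map and of its inverse.

Fix a Cayley graph of $\G$. An \emph{axis} of $(x,y)$ is a geodesic $(g_m)_{m\in\Z}$ converging to $x$ as $m\to+\infty$ and to $y$ as $m\to-\infty$. All the pairs $g_m^{-1}(x,y)$ lie in a fixed compact set $K\subset\L^{(2)}$. When $(x,y)$ ranges over a compact subset of $\L^{(2)}$, we index the axes so that $g_0$ stays in a finite set. The Anosov property can be stated as follows.

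\begin{prop}[Labourie \cite{labourie}, Guichard--Wienhard \cite{gw}, see also \cite{bps}]\label{prop:anosov}
There are $C,c>0$ such that, for every axis $(g_m)$ of a pair $(x,y)$, every $m\in\Z$ and every $k\geq0$, the map
$$g_m^{-1}g_{m+k}:T_{g_{m+k}^{-1}x,g_{m+k}^{-1}y}\to T_{g_m^{-1}x,g_m^{-1}y}$$
has norm at most $Ce^{-ck}$.
\end{prop}

For $k=1$ the inverses of these maps are uniformly bounded as well. Hence, for non-zero $v\in T_{x,y}$, the sequence $|g_m^{-1}v|$ goes from $0$ to $\infty$ with uniformly bounded ratios between consecutive terms.

Among all directions, $L_{x,y}$ is expanded the most. More precisely, for $(x,y)$ in a compact set and $m\geq0$,
\begin{equation}\label{eq:domination}
\big\|g_m^{-1}|W_{x,y}\big\|\leq Ce^{-cm}\big\|g_m^{-1}|L_{x,y}\big\|.
\end{equation}
Indeed, if $V_0=\ker\xi^*(x)\cap\ker\xi^*(y)$, then $W_{x,y}=\Hom(x,V_0)$ and $L_{x,y}=\Hom(x,y)$. The ratio of the two norms is thus the norm of $g_m^{-1}$ on $\Hom(y,V_0)\subset T_{y,x}$, and one applies Proposition \ref{prop:anosov} to the reversed axis.

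\subsection{The limit cone of Benoist}
Let $\sigma_1\geq\cdots\geq\sigma_d$ denote the singular values of a lift with determinant $\pm1$. The \emph{limit cone} of $\G$ is the smallest closed cone containing the vectors $(\lambda_1(\g),\ldots,\lambda_d(\g))$, for $\g\in\G$.

\begin{teo}[Benoist \cite{limite}]\label{teo:benoist}
The limit cone of a Zariski-dense subgroup $\G$ of $\PGL(d,\R)$ has non-empty interior in $\{t\in\R^d:\sum t_i=0\}$. It is the asymptotic cone of the set of vectors $(\log\sigma_1(\g),\ldots,\log\sigma_d(\g))$, for $\g\in\G$.
\end{teo}

\begin{lema}\label{lema:kappa}
Let $\kappa'>\kappa$. If $(x,y)$ and $a^{-1}(x,y)$ stay in a compact subset of $\L^{(2)}$ and $\|a\|$ stays bounded, then $\|a^{-1}\|\leq C\|a\|^{-\kappa'}$.
\end{lema}

\begin{proof}
A lift of $a$ sends the splitting $a^{-1}x\oplus\ker\xi^*(a^{-1}y)$ to $x\oplus\ker\xi^*(y)$, with blocks $t$ and $B$, and both splittings have angles bounded below. Since $\|a\|=\|B\|/|t|$ is bounded, one has $\sigma_1\asymp|t|$, $\sigma_2\asymp\|B\|$ and $\sigma_d\asymp\|B^{-1}\|^{-1}$. Thus $\|a\|\asymp\sigma_2/\sigma_1$ and $\|a^{-1}\|\asymp\sigma_1/\sigma_d$. Every non-zero vector of the limit cone satisfies $t_1-t_d<\kappa'(t_1-t_2)$. By Theorem \ref{teo:benoist}, $\sigma_1/\sigma_d\leq(\sigma_1/\sigma_2)^{\kappa'}$ for all but finitely many elements of $\G$.
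\end{proof}

\section{Polynomial maps between limit sets}\label{s:poly}

Consider now two groups $\G_1$ and $\G_2$ as in Section \ref{s:convex}. The objects attached to them are denoted by $\L_i$, $K_i$, $\Delta_i$ and $\kappa_i$. A tangent vector of $\P(\R^d)$ at $w\in\L_i$ will be called \emph{transverse} if it is not tangent to $H_w$.

\begin{defi}
An \emph{admissible map} from $\L_i$ to $\L_j$ is a non-constant polynomial map $E:\A_y\to\A_{y'}$, where $y\in\L_i$ and $y'\in\L_j$, such that $E(\L_i-\{y\})\subset\L_j$. It is \emph{transverse} if the image of $D_wE$ contains a transverse vector for some $w\in\L_i-\{y\}$, and \emph{tangent} otherwise. Its \emph{rank} is the maximal rank of its derivative, and it is \emph{dominant} if the rank is $d-1$.
\end{defi}

Dominant maps are transverse, by Lemma \ref{lema:zariski}. Composing with elements of $\G_i$ and $\G_j$ preserves all these notions, as well as the degree.

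We say that $E_n:\A_{y_n}\to\A_{y'_n}$ converges to $E:\A_y\to\A_{y'}$ if $y_n\to y$, $y_n'\to y'$ and $E_n\to E$ locally uniformly on $\A_y$. For polynomial maps of bounded degree the derivatives then converge too. So a non-constant limit of admissible maps of bounded degree is admissible, and it is tangent if they all are. We will often use that polynomial maps of bounded degree, between converging charts, have a convergent subsequence if they are uniformly bounded on a ball.

\begin{prop}\label{prop:periodic}
For every $D$ there is a dense set of points $x\in\L_j$ with the following property: if $E$ is an admissible map from $\L_i$ to $\L_j$ of degree at most $D$, and $E(z)=x$ for some $z\in\L_i$, then $E$ is transverse.
\end{prop}

\begin{proof}
There is $D'$, depending only on $D$ and $d$, such that any $k+1$ coordinates of a polynomial map of degree at most $D$ and rank $k$ satisfy a non-trivial polynomial relation of degree at most $D'$. Indeed, a polynomial of degree $e$ in these coordinates is determined, as a function, by its restriction to a generic $k$-dimensional affine subspace, and $\binom{De+k}{k}<\binom{e+k+1}{k+1}$ for large $e$.

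By Theorem \ref{teo:benoist} the limit cone is not contained in a finite union of hyperplanes. So there is $\g\in\G_j$ which acts diagonally on $T_{\g_+,\g_-}$, in such a way that distinct monomials of degree at most $D'$ in the eigen-coordinates are multiplied by numbers of distinct moduli. The property in the statement is $\G_j$-invariant, so it suffices to prove it for $x=\g_+$.

Assume that $E:T_{z,z'}\to T_{\g_+,y}$ is tangent, of degree at most $D$, and that $E(0)=0$. Let $(g_m)$ be an axis of $(z,z')$. For each $n$, the quantity
$$\sup_{|v|\leq1}|\g^{-n}Eg_m(v)|$$
tends to $\infty$ as $m\to-\infty$ and to $0$ as $m\to+\infty$. Its consecutive ratios are uniformly bounded, because the degree is. Choose $m(n)$ so that it lies in $[1,C]$. A subsequence of $\g^{-n}Eg_{m(n)}$ then converges to a tangent map $E'$ with values in $T_{\g_+,\g_-}$, which fixes $0$.

We may therefore assume that $y=\g_-$ and that $E$ has the least rank $k$ among all such maps. Let $P$ be a relation of degree at most $D'$ between $k+1$ coordinates of $E$. Then $P\circ\g^n$ vanishes on the image of $\g^{-n}Eg_{m(n)}$, and suitable multiples of $P\circ\g^n$ converge to a single monomial. Hence one of the corresponding $k+1$ coordinates of $E'$ vanishes identically. It follows that $E'$ has at most $k$ non-zero coordinates, so it takes values in a $k$-dimensional linear subspace $Y$. By minimality it has rank $k$.

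For a Zariski-dense set of points $w\in\L_i$ the image of $D_wE'$ is $Y$. Since $E'$ is tangent, $Y\subset H_{E'(w)}$. In particular $\g_+\in H_{E'(w)}$, and (\ref{eq:trans}) gives $E'(w)=\g_+$. Thus $E'$ is constant, which is a contradiction.
\end{proof}

\section{Transverse maps are isolated}\label{s:isolation}

The following proposition is the main step of the proof.

\begin{prop}\label{prop:isolation}
Assume that there exist transverse admissible maps from $\L_1$ to $\L_2$ and from $\L_2$ to $\L_1$. Let $E_n$ be admissible maps of bounded degree from one of these sets to the other, converging to a transverse map $E$. Then $E_n=E$ as rational maps for all large $n$.
\end{prop}

In this section $\L=\L_1\sqcup\L_2$, inside the disjoint union of two projective spaces, and $K=K_1\sqcup K_2$.

\subsection{Aligned sets}
Say that a finite set $A\subset\R$ is \emph{aligned} if, for some $i$ and some $(x,y)\in\L_i^{(2)}$, an affine isomorphism $\R\to L_{x,y}$ sends $A$ into $\L_i$. One-point sets are aligned, and the property is invariant under affine bijections of $\R$. One can always take for $x$ the image of a prescribed point of $A$.

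\begin{lema}\label{lema:chain}
For every $C>1$ there is $N$ such that no aligned set contains points $a_0<\cdots<a_N$ with $C^{-1}\leq a_{k+1}-a_k\leq C$ for all $k$.
\end{lema}

\begin{proof}
Assume that such sets exist for arbitrarily large even $N$. Take for $x$ the image of $a_{N/2}$, and let $v\in L_{x,y}$ be the image of $a_{N/2}+1$. Choose $g_m$ on an axis of $(x,y)$ with $|g_m^{-1}v|\asymp N^{-1/2}$, and let $(x_N,y_N)=g_m^{-1}(x,y)\in K$. Then $\L$ is $O(N^{-1/2})$-dense in a segment of $L_{x_N,y_N}$ centered at the origin and of length at least $cN^{1/2}$. In the limit $\L$ contains a line, contradicting Lemma \ref{lema:noline}.
\end{proof}

Small configurations give rise to aligned sets.

\begin{lema}\label{lema:flatten}
Let $p_n\to p$ in $\L$, let $\delta_n>0$ tend to $0$, and let $v_1,\ldots,v_k$ be tangent vectors at $p$. Assume that, in a chart around $p$, the set $\L$ contains points of the form $p_n+\delta_n(v_l+o(1))$ for each $l$. If $\theta$ is a linear form whose kernel is the tangent space of $H_p$, then $\{\theta(v_1),\ldots,\theta(v_k)\}$ is aligned.
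\end{lema}

\begin{proof}
Fix $y\neq p$ in the same limit set as $p$. On an axis of $(p_n,y)$ choose $g_{m(n)}$ such that $\delta_n\|g_{m(n)}^{-1}|L_{p_n,y}\|\in[1,C]$. Then $m(n)\to+\infty$, and we may assume that $g_{m(n)}^{-1}(p_n,y)\to(x',y')\in K$. Apply $g_{m(n)}^{-1}$ to the given points. By (\ref{eq:domination}) their $W$-components tend to $0$. Along a subsequence they thus converge to the points $\theta(v_l)e$, for some non-zero $e\in L_{x',y'}$ independent of $l$. These points lie in $\L$.
\end{proof}

\subsection{An invariant distribution}
Let $\scr S$ be the set of germs of smooth maps, at points of $\L$, which send $\L$ into $\L$. It is closed under composition, and it contains the germs of admissible maps and of the elements of $\G_1$ and $\G_2$. For $w\in\L$, let $F(w)$ be the set of tangent vectors $u$ at $w$ such that $D_wS(u)$ is not transverse for any germ $S\in\scr S$ at $w$. This is a linear subspace, it contains no transverse vector, and
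\begin{equation}\label{eq:F}
D_wS(F(w))\subset F(S(w))\quad\textrm{for all }S\in\scr S.
\end{equation}

\begin{lema}\label{lema:F}
Under the hypothesis of Proposition \ref{prop:isolation}, $F$ is continuous and has constant dimension $j\leq d-2$. Every transverse admissible map has rank greater than $j$.
\end{lema}

\begin{proof}
The graph of $F$ is closed, because a germ at $w$ is defined at the nearby points. So $\dim F$ is upper semicontinuous and invariant. By minimality it is a constant $j_i$ on $\L_i$, and $F$ is continuous. The pair $(w,F(w))$ is a partial flag of $\R^d$ depending equivariantly on $w$, so Lemma \ref{lema:zariski} applies to it.

Let $E$ be a transverse admissible map from $\L_i$ to $\L_{i'}$, of rank $k$. By Lemma \ref{lema:zariski}, the space $D_wE(F(w))$ has dimension $\min\{j_i,k\}$ for $w$ in a dense open subset of $\L_i$. By (\ref{eq:F}) it contains no transverse vector, whereas the image of $D_wE$ does for $w$ in a non-empty open subset. Hence $j_i<k$, and then (\ref{eq:F}) gives $j_i\leq j_{i'}$. There are transverse maps in both directions, so $j_1=j_2$.
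\end{proof}

\begin{lema}\label{lema:two}
If $u_1$ and $u_2$ are tangent vectors at $w\in\L$ which do not lie in $F(w)$, there is $S\in\scr S$ such that both $D_wS(u_1)$ and $D_wS(u_2)$ are transverse.
\end{lema}

\begin{proof}
Say that $w\in\L_i$, and let $\Pi_l=F(w)\oplus\R u_l$. By Theorem \ref{teo:benoist} some $\g\in\G_i$ has eigenvalues of distinct moduli. Let $(\g_+,\Pi)$ be its attracting fixed point in the flag manifold of tangent $(j+1)$-planes. Its basin is Zariski-open, so there is $g\in\G_i$ with $\g^ng(w,\Pi_l)\to(\g_+,\Pi)$ for $l=1,2$.

Since $\dim\Pi>j$, some germ $S_0\in\scr S$ at $\g_+$ sends a vector of $\Pi$ to a transverse vector. For large $n$ the same holds for $S=S_0\g^ng$ and each $\Pi_l$. As $S$ sends no vector of $F(w)$ to a transverse one, $D_wS(u_l)$ is transverse.
\end{proof}

\subsection{Proof of Proposition \ref{prop:isolation}}
Say that $E:\A_y\to\A_{y'}$ goes from $\L_1$ to $\L_2$, and assume by contradiction that $E_n\neq E$ for all $n$. In affine coordinates on $\A_y$ and $\A_{y'}$ one has $E_n=P_n/Q_n$, with polynomials of bounded degree such that $P_n\to E$ and $Q_n\to1$. Let $\delta_n>0$ be the norm of $P_n-Q_nE$. Then $\delta_n\to0$ and, along a subsequence,
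\begin{equation}\label{eq:variation}
E_n=E+\delta_n(\tau+o(1))
\end{equation}
locally uniformly on $\A_y$, where $\tau$ is a non-zero polynomial map.

\medskip
\noindent\emph{First step: the open set $U=\{w\in\L_1-\{y\}:\tau(w)\notin F(E(w))\}$ is non-empty.}

By the proof of Lemma \ref{lema:F}, one has $F(E(w))=D_wE(F(w))$ on a dense open subset of $\L_1$. If $U$ were empty, the algebraic condition
$$\tau(w)\wedge D_wE(e_1)\wedge\cdots\wedge D_wE(e_j)=0$$
would hold there, for every basis $(e_l)$ of $F(w)$. By Lemma \ref{lema:zariski} it would then hold for all $w\in\A_y$ and all vectors $e_1,\ldots,e_j$. Since $E$ has rank greater than $j$, this forces $\tau=0$.

\medskip
\noindent\emph{Second step: moving the perturbation to any transverse vector.}

Let $u$ be a transverse vector at $w\in\L$, and let $\Pi=F(w)\oplus\R u$. We claim that some germ $S\in\scr S$ sends $w$ into $U$ and is such that $D_w(ES)$ is injective on $\Pi$. If $w\in\L_1$ one can take $S\in\G_1$, by Lemma \ref{lema:zariski} and because $E$ has rank greater than $j$. If $w\in\L_2$, the same argument applied to a transverse map from $\L_2$ to $\L_1$ first carries $\Pi$ injectively to a $(j+1)$-plane based on $\L_1$, and one continues as before.

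By (\ref{eq:F}), $D_w(ES)$ sends $F(w)$ onto $F(ES(w))$, so it sends $u$ outside this space. The vector $\tau(S(w))$ also lies outside it. Let $S'$ be given by Lemma \ref{lema:two} for these two vectors, and put $\Phi=S'ES$ and $\Phi_n=S'E_nS$. For large $n$ these maps are defined on a fixed neighborhood of $w$, where they send $\L$ into $\L$. By (\ref{eq:variation}),
$$\Phi_n=\Phi+\delta_n(\eta+o(1))$$
uniformly, where $\eta$ is continuous. Both $D_w\Phi(u)$ and $\eta(w)$ are transverse.

The last two conditions are open in $(w,u)$, so finitely many choices of $S$ and $S'$ suffice for all $(w,z)\in K$ and all unit vectors $u\in L_{w,z}$. We obtain a constant $C_1$ such that, for each such $(w,u)$, one of these choices satisfies
\begin{equation}\label{eq:ratio}
C_1^{-1}\leq\left|\frac{\theta(\eta(w))}{\theta(D_w\Phi(u))}\right|\leq C_1,
\end{equation}
where $\ker\theta$ is the tangent space of $H_{\Phi(w)}$.

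\medskip
\noindent\emph{Third step: there is $C_2$ such that, if $A$ is aligned, then so is $A\cup(A+t)$ for some $t\in[C_2^{-1},C_2]$.}

We may assume that $0\in A$ and that $Av\subset\L$, for some non-zero $v\in L_{x,z}$. Apply $g_m^{-1}$, for $g_m$ on an axis of $(x,z)$ and a suitable $m=m(n)$. We get pairs $(w_n,z_n)\in K$ and vectors $v_n\in L_{w_n,z_n}$ such that $Av_n\subset\L$ and $|v_n|/\delta_n\in[1,C]$, where $C$ does not depend on $A$. Along a subsequence $(w_n,z_n)$ converges, with $w_n\to w$, and $v_n/\delta_n\to su$ for a unit vector $u$ and some $s\in[1,C]$.

Take $\Phi$ and $\Phi_n$ satisfying (\ref{eq:ratio}) at $(w,u)$. The images of $Av_n$ under $\Phi$ and $\Phi_n$ are points of $\L$ of the form
$$\Phi(w_n)+\delta_n\big(as\,D_w\Phi(u)+\varepsilon\,\eta(w)+o(1)\big),\qquad a\in A,\ \varepsilon\in\{0,1\}.$$
By Lemma \ref{lema:flatten}, $A\cup(A+t)$ is aligned for $t=\theta(\eta(w))/(s\,\theta(D_w\Phi(u)))$. This set is a translate of $A\cup(A+|t|)$, and (\ref{eq:ratio}) gives the required bounds on $|t|$.

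\medskip
Start with $A=\{0\}$ and apply the third step $N$ times. The resulting aligned set contains $0,t_1,t_1+t_2,\ldots,t_1+\cdots+t_N$, with every $t_k$ in $[C_2^{-1},C_2]$. For large $N$ this contradicts Lemma \ref{lema:chain}. \qed

\section{Blow-ups}\label{s:blowup}

Fix $r>\kappa'>\max\{\kappa_1,\kappa_2\}$, let $D$ be the integer part of $r$, and fix $y_i\in\L_i$. In this section $f$ is a $C^r$-diffeomorphism from an open subset of $\A_{y_1}$ to an open subset of $\A_{y_2}$. We are given a non-empty compact subset $X\subset\L_1$ of its domain with $f(X)\subset\L_2$, and we assume that
\begin{equation}\label{eq:contact}
d_\P(f(w),\L_2)\leq Cd_\P(w,X)^r,\qquad d_\P(f^{-1}(w'),\L_1)\leq Cd_\P(w',f(X))^r
\end{equation}
for $w\in\L_1$ near $X$ and $w'\in\L_2$ near $f(X)$. These hypotheses are symmetric in $f$ and $f^{-1}$.

\begin{defi}
A \emph{zoom} is a sequence $a_n\in\G_1$, together with points $x_n\in X$, such that $a_n^{-1}(x_n,y_1)$ converges to some $(x,y)\in\L_1^{(2)}$ and such that the norm $s_n$ of $a_n$, as a linear map into $T_{x_n,y_1}$, tends to $0$.

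A \emph{blow-up} of $f$ along this zoom is an admissible map $h:\A_y\to\A_{y'}$ of degree at most $D$ which is the locally uniform limit of a subsequence of $b_n^{-1}fa_n$, for some $b_n\in\G_2$ with $b_n^{-1}y_2\to y'$.
\end{defi}

Zooms exist: by Proposition \ref{prop:anosov}, one can extract them from axes. In the next two lemmas a zoom is fixed.

\begin{lema}\label{lema:forward}
There is a blow-up of $f$ along the zoom.
\end{lema}

\begin{proof}
Let $J_n:T_{x_n,y_1}\to T_{f(x_n),y_2}$ be the Taylor polynomial of degree $D$ of $f$ at $x_n$, and let $(g_m)$ be an axis of $(f(x_n),y_2)$. Put
$$M(m)=\sup_{|v|\leq1}|g_m^{-1}J_na_n(v)|.$$
Since $f$ is a diffeomorphism, $M(0)\asymp s_n$. As $m\to+\infty$, $M(m)$ tends to $\infty$ with bounded consecutive ratios. So for large $n$ there is $m\geq0$ with $M(m)\in[1,C]$, and we let $b_n=g_m$. A subsequence of $b_n^{-1}J_na_n$ converges to a non-constant polynomial map $h$.

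One has $s_n\leq C\|b_n\|$, so Lemma \ref{lema:kappa} gives $\|b_n^{-1}\|\leq Cs_n^{-\kappa'}$. On a compact subset of $\A_y$ one has $fa_n-J_na_n=O(s_n^r)$, hence $b_n^{-1}fa_n-b_n^{-1}J_na_n=O(s_n^{r-\kappa'})\to0$. Likewise, by (\ref{eq:contact}), for $w\in\L_1-\{y\}$ the point $b_n^{-1}fa_n(w)$ is at distance $O(s_n^{r-\kappa'})$ from $\L_2$. Thus $h$ is admissible.
\end{proof}

\begin{lema}\label{lema:backward}
For every $w\in\L_1-\{y\}$ there are $c_n\in\G_2$ such that, along a subsequence, $a_n^{-1}f^{-1}c_n$ converges locally uniformly to an admissible map $\psi_w:T_{z,z'}\to T_{x,y}$ of degree at most $D$. Here $(z,z')\in K_2$, $z'=\lim c_n^{-1}y_2$, and
\begin{equation}\label{eq:psi}
\psi_w(0)=w,\qquad 1\leq\sup_{|v|\leq1}|\psi_w(v)-w|\leq C,
\end{equation}
with $C$ independent of $w$. Moreover, $\psi_x$ can be taken to be a blow-up of $f^{-1}$.
\end{lema}

\begin{proof}
If $w=x$ let $z_n=f(x_n)$. Otherwise use (\ref{eq:contact}) to choose $z_n\in\L_2$ at distance $O(s_n^r)$ from $f(a_nw)$. By Lemma \ref{lema:kappa}, $\|a_n^{-1}\|\leq Cs_n^{-\kappa'}$, so in both cases $a_n^{-1}f^{-1}(z_n)\to w$.

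Write the Taylor polynomial of degree $D$ of $f^{-1}$ at $z_n$ as $f^{-1}(z_n)+J_n$, where $J_n:T_{z_n,y_2}\to T_{x_n,y_1}$ vanishes at $0$. Let $(g_m)$ be an axis of $(z_n,y_2)$ and put
$$M(m)=\sup_{|v|\leq1}|a_n^{-1}J_ng_m(v)|.$$
Then $M(0)\geq c/s_n$, and $M(m)\to0$ as $m\to+\infty$ with uniformly bounded consecutive ratios. Choose $m\geq0$ with $M(m)\in[1,C]$, and let $c_n=g_m$. A subsequence of $a_n^{-1}(f^{-1}(z_n)+J_nc_n)$ converges to a polynomial map $\psi_w$ satisfying (\ref{eq:psi}).

The polynomial $J_nc_n$ is $O(s_n)$ on the unit ball, hence so is its linear part. The linear part of $J_n$ is uniformly invertible, so $\|c_n\|=O(s_n)$. Thus $c_n$ sends bounded sets to within $O(s_n)$ of $f(x_n)$. On these images the Taylor remainder and the error in (\ref{eq:contact}) are $O(s_n^r)$, and both tend to $0$ after applying $a_n^{-1}$. This proves the convergence and shows that $\psi_w$ is admissible. Finally, when $w=x$ the sequence $c_n$ is a zoom for $f^{-1}$.
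\end{proof}

By Proposition \ref{prop:periodic}, some $\psi_w$ is a transverse map from $\L_2$ to $\L_1$. Exchanging $f$ and $f^{-1}$ gives a transverse map from $\L_1$ to $\L_2$. \emph{The hypothesis of Proposition \ref{prop:isolation} is therefore satisfied.}

\begin{prop}\label{prop:dominant}
Every blow-up $h:\A_y\to\A_{y'}$ of $f$ is a bijection with polynomial inverse, and it sends $\L_1-\{y\}$ onto $\L_2-\{y'\}$.
\end{prop}

\begin{proof}
Pass to the subsequence along which $b_n^{-1}fa_n\to h$, and apply Lemma \ref{lema:backward} to it. For every $w$ one has
$$h\circ\psi_w=\lim b_n^{-1}c_n,$$
a limit of elements of $\G_2$. If $\psi_w$ is dominant, this limit is not constant. By Lemma \ref{lema:delta} the sequence $b_n^{-1}c_n$ then takes finitely many values. We conclude that
\begin{equation}\label{eq:inverse}
\psi_w\textrm{ dominant}\quad\Longrightarrow\quad h\circ\psi_w=b\textrm{ for some }b\in\G_2\textrm{ with }bz'=y'.
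\end{equation}

Assume that $h$ is not dominant. By (\ref{eq:inverse}) no $\psi_w$ is dominant, so the image of each $\psi_w$ lies in a proper algebraic subset of $\P(\R^d)$. By Lemma \ref{lema:zariski} such a subset meets $\L_1$ in a closed set with empty interior.

The space of admissible maps of degree at most $D$ is second countable. By Proposition \ref{prop:isolation}, its transverse elements therefore define only countably many rational maps. Since $w$ lies in the image of $\psi_w$, Baire's theorem shows that $\psi_w$ is tangent for a dense set of points $w\in\L_1$.

Now let $w_0\neq y$ be any point of $\L_1$, and let $w$ tend to $w_0$ within this dense set. By (\ref{eq:psi}) and the compactness of $K_2$, the maps $\psi_w$ accumulate on a tangent admissible map, of degree at most $D$, which sends a point of $\L_2$ to $w_0$. This contradicts Proposition \ref{prop:periodic}.

Hence every blow-up of $f$ is dominant, and by symmetry so is every blow-up of $f^{-1}$. In particular $\psi_x$ is dominant. By (\ref{eq:inverse}), the admissible map $\psi=\psi_xb^{-1}:\A_{y'}\to\A_y$ satisfies $h\psi=\id$. Then $\psi h$ is the identity on the image of $\psi$, which is Zariski-dense, so $\psi h=\id$.
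\end{proof}

\section{Proof of Theorem A}\label{s:proofA}

We keep the hypotheses of Section \ref{s:blowup}. Denote by $\scr G$ the set of those $g\in\PGL(d,\R)$ such that $g\L_1=\L_2$ and $gH_x=H_{gx}$ for all $x\in\L_1$.

\begin{prop}\label{prop:projective}
Every blow-up $h$ of $f$ belongs to $\scr G$.
\end{prop}

\begin{proof}
Let $\g\in\G_1$ be non-torsion with $\g_+\neq y$. By Proposition \ref{prop:dominant}, the map $h:\A_y\to\A_{y'}$ itself satisfies the hypotheses of Section \ref{s:blowup} with $X=\{\g_+\}$, and $(\g^n)$ is a zoom for it. Hence, for some $b_n\in\G_2$, a subsequence of $b_n^{-1}h\g^n$ converges to a dominant admissible map. The terms of this sequence are admissible and have the same degree as $h$. By Proposition \ref{prop:isolation} two of them coincide. So there are $k>0$ and $b\in\G_2$ such that
\begin{equation}\label{eq:conj}
h\g^k=bh
\end{equation}
as rational maps.

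Let $I\subset\P(\C^d)$ be the indeterminacy locus of the birational map $h$. It is closed and lies in the complexification of $H_y$, and by (\ref{eq:conj}) it is invariant under $\g^k$. Assume that it contains a point $\zeta$. The hyperplanes $H_x$ are Zariski-dense, so we can choose $\g$ with $\g_+\neq y$ and with $\zeta$ outside the complexification of $H_{\g_-}$. Then $\g^{kn}\zeta\to\g_+$, so $\g_+\in H_y$, contradicting (\ref{eq:trans}).

Thus $h$ is a birational morphism of $\P(\C^d)$ defined over $\R$, that is, an element of $\PGL(d,\R)$. Taking closures gives $h\L_1=\L_2$. By (\ref{eq:conj}), $h$ sends $\g_-$ to $b_-$ and $H_{\g_-}$ to $H_{b_-}$. The points $\g_-$ are dense in $\L_1$, so $h\in\scr G$.
\end{proof}

If $b_n^{-1}fa_n\to h$ and we put $e_n=b_nha_n^{-1}\in\scr G$, then
\begin{equation}\label{eq:identity}
a_n^{-1}e_n^{-1}fa_n\to\id\quad\textrm{locally uniformly on }\A_y.
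\end{equation}
It remains to show that $e_n$ does not depend on the scale.

\begin{prop}\label{prop:local}
There is a locally constant map $x\mapsto g_x$ from $X$ to $\scr G$ such that $f(x)=g_x(x)$. Moreover, for each $x\in X$ there is a zoom with $x_n=x$ for which (\ref{eq:identity}) holds with $e_n=g_x$.
\end{prop}

\begin{proof}
For each $x\in X$ choose an axis of $(x,y_1)$, and call its vertices of non-negative index the \emph{ray} of $x$. Let $R\subset\G_1$ be the union of these rays. Every sequence tending to infinity in $R$ has a subsequence which is a zoom. By Lemma \ref{lema:forward} and Proposition \ref{prop:projective}, it has a further subsequence satisfying (\ref{eq:identity}).

For $a\in R$ let $B_a$ be the ball of points at distance at least $\pi/4$ from $H_{a^{-1}y_1}$. By the previous paragraph we can choose $e(a)\in\scr G$ such that
$$\sup_{w\in B_a}d_\P\big(a^{-1}e(a)^{-1}fa(w),w\big)\to0\quad\textrm{as }a\to\infty\textrm{ in }R.$$
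If a zoom $a_n\in R$ satisfies (\ref{eq:identity}), then the elements $a_n^{-1}e(a_n)^{-1}e_na_n$ of $\Delta_1$ converge to the identity. Since $\Delta_1$ is discrete, $e(a_n)=e_n$ for large $n$.

We claim that, given $\ell$, one has $e(a)=e(a')$ for all but finitely many pairs $a,a'\in R$ at word distance at most $\ell$. Otherwise there are zooms $a_n$ and $a_n'=a_nc$ in $R$, with $c$ fixed, such that $e(a_n)\neq e(a_n')$ and $a_n$ satisfies (\ref{eq:identity}). Conjugating by $c$ shows that $a_n'$ satisfies (\ref{eq:identity}) with the same $e_n$. Hence $e(a_n)=e_n=e(a'_n)$ for large $n$, which proves the claim.

With $\ell=1$, the claim shows that $e$ takes a constant value $g_x$ on the ray of $x$, beyond an index which does not depend on $x$. By hyperbolicity there is $\ell$ such that the rays of two sufficiently close points of $X$ stay within distance $\ell$ of each other for an arbitrarily long time. So $g_x$ is locally constant in $x$.

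Finally, along a zoom extracted from the ray of $x$, (\ref{eq:identity}) holds with $e_n=g_x$. Evaluating at $a_n^{-1}x$ shows that $|a_n^{-1}g_x^{-1}f(x)|\to0$. Since $\|a_n\|\to0$, we get $g_x^{-1}f(x)=x$.
\end{proof}

We can now prove Theorem A. Choose $y_i\in\L_i-\{x_i\}$. The hypotheses of Section \ref{s:blowup} hold with $X=\{x_1\}$, and Proposition \ref{prop:local} gives $g\in\scr G$ with $gx_1=x_2$. Then $g\Delta_1g^{-1}=\Delta_2$. By Lemma \ref{lema:delta}, both $g\G_1g^{-1}$ and $\G_2$ have finite index in this group. \qed

\section{Proof of rigidity statements}\label{s:rigidity}

\subsection*{Proof of Theorem B}
Let $x\in U\cap\L_1$, and choose $y_1\in\L_1-\{x\}$ and $y_2\in\L_2-\{f(x)\}$. After restricting $f$, the hypotheses of Section \ref{s:blowup} hold with $X$ a small compact neighborhood of $x$ in $\L_1$, since the left-hand sides in (\ref{eq:contact}) vanish. By Proposition \ref{prop:local}, $f=g_x$ on a neighborhood of $x$ in $\L_1$. \qed

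\subsection*{Proof of Corollary \ref{cor:aut}}
Take $\G_1=\G_2$, so that $\scr G=\Delta_1$. By the previous proof, a germ of $C^r$-diffeomorphism preserving $\L_1$ coincides on $\L_1$ with an element of $\Delta_1$. This applies in particular to any projective transformation preserving $\L_1$, which then equals that element by Lemma \ref{lema:zariski}. So the stabilizer of $\L_1$ is $\Delta_1$, and Lemma \ref{lema:delta} completes the proof. \qed

\subsection*{Proof of Theorem C}
Since $r>1$, one has $d_\P(\phi(w),\phi(x))\asymp d_\P(w,x)$ near $x$. Hence $(\L_1,x)$ and $(\L_2,\phi(x))$ agree to order $r$ by means of $f$. Proposition \ref{prop:local} gives $g\in\scr G$ and a zoom $a_n=\rho_1(\g_n)$ at $x$ with $a_n^{-1}g^{-1}fa_n\to\id$ on $\A_y$.

By Lemma \ref{lema:kappa}, replacing $f$ by $\phi$ introduces an error $O(s_n^{r-\kappa'})$, so $a_n^{-1}g^{-1}\phi a_n\to\id$ on $\L_1-\{y\}$. By equivariance,
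$$a_n^{-1}g^{-1}\phi a_n=k_n\,g^{-1}\phi,\qquad\textrm{where }k_n=\rho_1(\g_n)^{-1}g^{-1}\rho_2(\g_n)g\in\Delta_1.$$
Thus $k_n$ converges to an injective map on $\L_1$ minus a point. By Lemma \ref{lema:delta} it has a constant subsequence, with value $k$ say. Then $\phi$ is the restriction of the projective transformation $gk^{-1}$. Since $\L_1$ is Zariski-dense, this transformation conjugates $\rho_1$ to $\rho_2$. \qed

\end{document}
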